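\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tM}{\tilde{\mathcal{M}}}

\begin{document}

\title{Classification of actions of compact groups on the injective factors of type II}
\author{Claude}
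\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify all actions of a second countable compact group on the injective factor of type II$_1$ up to conjugacy, and on the injective factor of type II$_\infty$ up to cocycle conjugacy. The main invariant is the relative commutant of the factor in the crossed product, with its natural action and coaction. This extends the theorems of Jones and Jones--Takesaki from finite and abelian groups to arbitrary compact groups.
\end{abstract}

\section{Introduction}

After the work of A. Connes on single automorphisms, V. F. R. Jones classified all actions of a finite group on the injective II$_1$ factor $\cR_0$ by a characteristic invariant and an inner invariant \cite{Jo}. Jones and Takesaki did the same for compact abelian groups acting on injective semifinite factors \cite{JT}. For non-abelian compact groups, two extreme cases are understood. Ergodic actions are described by representation theoretic data \cite{Wa}. Minimal actions on $\cR_0$ are unique up to conjugacy, by Popa--Wassermann \cite{PW} and Masuda--Tomatsu \cite{MT-min}; Ocneanu had announced results on actions with factorial fixed point algebra, which remained unpublished. In general the fixed point algebra has a center, possibly diffuse, and a large relative commutant. As far as we know, the classification of such actions has remained open. Recent progress on non-discrete groups concerns flows \cite{HM} and centrally free actions of groups with a compact open subgroup \cite{Ni}.

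By duality, an action of a compact group $G$ corresponds to a Roberts action of $\mathrm{Rep}(G)$ on the crossed product \cite{Ro}. Extending a theorem of Izumi \cite{Iz}, Masuda proved that modularly free Roberts actions of a finitely generated strongly amenable C$^*$-tensor category on the injective III$_1$ factor are unique \cite{Ma}. His idea is to lift a \emph{prescribed} isomorphism of standard invariants on a generating object by Popa's theorem \cite{Po}, and then to carry the lift to all objects by compressing it with isometries. Tomatsu later classified centrally free actions of all amenable categories \cite{To}. These theorems reach minimal actions, but the dual of a general action is not free. Centers have been treated for multifusion categories \cite{BCEGP}, where they are finite dimensional, and for groupoids \cite{ST}, \cite{PSV}, where all simple objects are invertible.

In this paper, we classify all actions of $G$ on $\cR_0$ and on the injective II$_\infty$ factor $\cR_{0,1}$ (Theorem \ref{thm:main}). The role of the characteristic invariant is played by $\cM'\cap(\cM\rtimes G)$, equipped with the adjoint action and the dual coaction. We deduce this from a classification of Roberts actions which assumes neither factoriality nor freeness (Theorem \ref{thm:Roberts}). We prove that the invariant is complete; we do not give an axiomatic description of its range.

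The proof studies the space of all lifts of a given isomorphism of standard invariants. On a factor this space is nonempty by Tomatsu's theorem, and we show that inner perturbations act on it with dense orbits, as in a theorem of Loi \cite{Loi}. On an algebra with center, the Roberts action defines a hyperfinite equivalence relation. Masuda's compression formula extends a lift from one point of a finite class to the whole class. Density of orbits then lets us pass to the limit along finite subrelations. This last step is modelled on the cohomology lemma of Bures, Connes, Krieger and Sutherland, as used in \cite{JT}.

\section{Lifts of standard invariants}\label{sec:lift}

We refer to \cite{NT} for C$^*$-tensor categories, to \cite{Ta} for direct integrals and crossed products, and to \cite{Ke} for measurable selection. Von Neumann algebras have separable preduals. Homomorphisms are normal, but need not be unital. For homomorphisms $\rho_1,\rho_2$ into $\cP$, put
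\[
(\rho_1,\rho_2)=\{a\in\rho_2(1)\cP\rho_1(1)\mid a\rho_1(x)=\rho_2(x)a \mbox{ for all } x\}.
\]
In \S\ref{sec:lift} and \S\ref{sec:center}, the algebras $\cP$ and $\cQ$ are either both of type I$_\infty$ (\emph{case I}), or both injective of type II$_\infty$ with fixed faithful normal semifinite traces $\Tr$ (\emph{case II}).

\begin{df}\label{df:pair}
\upshape
(1) A \emph{matched pair} over a monoid $\cS$ consists of monoid homomorphisms $\eta\mapsto\rho_\eta$ and $\eta\mapsto\sigma_\eta$ into the endomorphisms of $\cP$ and of $\cQ$, and linear bijections $\theta\colon(\rho_\eta,\rho_\zeta)\to(\sigma_\eta,\sigma_\zeta)$, such that

(a) $\theta$ preserves compositions and adjoints;

(b) $\theta(a\rho_\eta(b))=\theta(a)\sigma_\eta(\theta(b))$ for $a\in(\rho_\eta,\rho_{\eta'})$ and $b\in(\rho_\zeta,\rho_{\zeta'})$, where $a\rho_\eta(b)$ is regarded as an element of $(\rho_{\eta\zeta},\rho_{\eta'\zeta'})$.

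\noindent We identify the two centers through $\theta$ and denote them by $Z$. In case II we also require:

(c) for each positive $a\in(\rho_\eta,\rho_\eta)$ there is $h\in Z_+$ with $\Tr(a\rho_\eta(\cdot))=\Tr(h\,\cdot)$ on $\cP_+$ and $\Tr(\theta(a)\sigma_\eta(\cdot))=\Tr(h\,\cdot)$ on $\cQ_+$.

\noindent (2) A \emph{lift} is a pair $(\pi,u)$, where $\pi\colon\cP\to\cQ$ is an isomorphism, trace preserving in case II, and $u_\eta\in(\sigma_\eta\pi,\pi\rho_\eta)$ satisfy

(i) $u_1=1$, $u_\eta^*u_\eta=\sigma_\eta(1)$ and $u_\eta u_\eta^*=\pi\rho_\eta(1)$;

(ii) $u_{\eta\zeta}=u_\eta\sigma_\eta(u_\zeta)$;

(iii) $\pi(a)u_\eta=u_\zeta\theta(a)$ for $a\in(\rho_\eta,\rho_\zeta)$.
\end{df}

Thus a lift is a cocycle conjugacy whose Loi invariant is $\theta$. By (iii), $\pi$ is the identity on $Z$. Let $I(\cS)$ be the set of lifts, with the $u$-topology on $\pi$ and the strong$^*$ topology on each $u_\eta$. If $\cS$ is countable, $I(\cS)$ is a closed subset of a countable product of Polish spaces. A unitary $v\in\cQ$ acts by
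\[
v\cdot(\pi,u)=\bigl(\Ad v\circ\pi,\ (vu_\eta\sigma_\eta(v^*))_\eta\bigr).
\]
We say that $\cS$ has \emph{property} (L) if $I(\cS)$ is nonempty and every orbit of this action is dense.

A submonoid $\cS_0\subset\cS$ \emph{generates} $\cS$ if for each $\eta\in\cS$ there are finitely many $\zeta_i\in\cS_0$ and $T_i\in(\rho_\eta,\rho_{\zeta_i})$ with $\sum_iT_i^*T_i=\rho_\eta(1)$. The next lemma is the argument of \cite[Theorem 3.4]{Ma} in our setting.

\begin{lem}\label{lem:compress}
If $\cS_0$ generates $\cS$, then the restriction $I(\cS)\to I(\cS_0)$ is an equivariant homeomorphism.
\end{lem}

\noindent\textbf{Proof.}
Let $(\pi,u)\in I(\cS_0)$. By (iii), the only possible extension is
\begin{equation}\label{eq:W}
W_\eta=\sum_i\pi(T_i^*)u_{\zeta_i}\theta(T_i)\in(\sigma_\eta\pi,\pi\rho_\eta),
\end{equation}
and it depends continuously on $(\pi,u)$. For $\zeta\in\cS_0$ and $a\in(\rho_\zeta,\rho_\eta)$, condition (iii) applied to $T_ia$ gives
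\begin{equation}\label{eq:char}
W_\eta\theta(a)=\pi(a)u_\zeta .
\end{equation}
The ranges of these $\theta(a)$ span $\sigma_\eta(1)$. Hence (\ref{eq:char}) determines $W_\eta$. So $W_\eta$ does not depend on the $T_i$, it equals $u_\eta$ for $\eta\in\cS_0$, and it satisfies (iii). Condition (i) follows by applying (iii) to $T_iT_j^*$. Finally, for $\zeta'\in\cS_0$ and $a'\in(\rho_{\zeta'},\rho_{\eta'})$,
\[
W_\eta\sigma_\eta(W_{\eta'})\theta(a\rho_\zeta(a'))
=\pi(a)u_\zeta\sigma_\zeta(\pi(a')u_{\zeta'})
=\pi(a\rho_\zeta(a'))u_{\zeta\zeta'} .
\]
The ranges of the $\theta(a\rho_\zeta(a'))$ span $\sigma_{\eta\eta'}(1)$, so (ii) holds. \hfill$\Box$

\medskip

We will need to add subobjects. The \emph{completion} of $\cS$ is the set of triples $\eta=(X,S,\tilde S)$, where $X\in\cS$, and $S\in\cP$, $\tilde S\in\cQ$ are partial isometries with $SS^*\in(\rho_X,\rho_X)$ and $\tilde S\tilde S^*=\theta(SS^*)$. For $\zeta=(X',T,\tilde T)$ and $a\in(\rho_\eta,\rho_\zeta)$, we set
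\begin{gather*}
\rho_\eta=S^*\rho_X(\cdot)S,\qquad \sigma_\eta=\tilde S^*\sigma_X(\cdot)\tilde S,\\
\eta\zeta=(XX',\rho_X(T)S,\sigma_X(\tilde T)\tilde S),\qquad
\theta(a)=\tilde T^*\theta(TaS^*)\tilde S .
\end{gather*}
This is again a matched pair, and $\cS$ generates it. We call $\eta$ \emph{unital} if $\rho_\eta(1)=1$ and $\sigma_\eta(1)=1$. If $\rho_X$ is unital, a nonzero projection $p\in(\rho_X,\rho_X)$ is properly infinite, hence equivalent to its central support. The projection $\theta(p)$ is also properly infinite and has the same central support. So we may always choose $S$ and $\tilde S$ with $SS^*=p$ and with $S^*S$, $\tilde S^*\tilde S$ equal to this central support.

We now recall the classification on a factor. A rigid C$^*$-tensor category, always with simple unit and countably many simple objects, is \emph{amenable} if it satisfies the F\o lner condition for the weights $d(\xi)^2$. A cocycle action $(\rho,c)$ is a unitary tensor functor into unital endomorphisms, with $\rho_X\rho_{X'}=\Ad c_{X,X'}\circ\rho_{XX'}$. On a factor, it is \emph{free} if it is fully faithful. A cocycle conjugacy from $(\rho,c^\rho)$ to $(\sigma,c^\sigma)$ is an isomorphism $\pi$ together with unitaries $v_X\in(\sigma_X\pi,\pi\rho_X)$, natural in $X$, such that
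\begin{equation}\label{eq:cc}
\pi(c^\rho_{X,X'})v_{XX'}=v_X\sigma_X(v_{X'})c^\sigma_{X,X'} .
\end{equation}

\begin{thm}[Tomatsu]\label{thm:Tomatsu}
Let $\rho$ and $\sigma$ be free cocycle actions of an amenable rigid C$^*$-tensor category on $\cR_{0,1}$, with $\Tr\circ\rho_\xi=\Tr\circ\sigma_\xi$ for all simple $\xi$. Then they are cocycle conjugate by a trace preserving automorphism.
\end{thm}

This is a special case of the classification theorem of \cite[\S5]{To}. For a properly infinite factor, that theorem says the following. Two centrally free cocycle actions of an amenable category are cocycle conjugate by an approximately inner automorphism, provided that $\rho_X$ and $\sigma_X$ are approximately unitarily equivalent for all $X$. The proviso means that there are unitaries $w_k$ with $\|w_k(\psi\circ\phi^\rho_X)w_k^*-\psi\circ\phi^\sigma_X\|\to0$ for all normal $\psi$, where $\phi_X$ is the standard left inverse.

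On $\cR_{0,1}$, a free action is centrally free \cite[Theorem 4.12]{MT-endo}. Let $\xi$ be simple and $\Tr\circ\rho_\xi=t\Tr$. Then $\Tr(h\phi^\rho_\xi(\cdot))=t^{-1}\Tr(\rho_\xi(h)\,\cdot)$, and likewise for $\sigma$. Moreover $\rho_\xi$ and $\sigma_\xi$ are unitarily equivalent on each $B(\ell^2)\otimes M_{2^k}(\mathbb{C})\subset\cR_{0,1}$. This gives the proviso for simple objects, and direct sums give it in general.

The following is a categorical form of Loi's description of approximately inner automorphisms of strongly amenable subfactors \cite{Loi}.

\begin{prop}\label{prop:factor}
Let $\cP$ and $\cQ$ be factors, and let all elements of $\cS$ be unital. Suppose that $\cS$, with morphism spaces $(\rho_\eta,\rho_\zeta)$, is an amenable rigid C$^*$-tensor category. Then $\cS$ has property {\upshape(L)}.
\end{prop}

\noindent\textbf{Proof.}
In case I, each $\rho_\eta$ is a finite multiple of the identity, so $\{1\}$ generates $\cS$. All automorphisms of $\cQ$ are inner, and Lemma \ref{lem:compress} applies.

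In case II, lifts exist by (c) and Theorem \ref{thm:Tomatsu}. Let $\cG(\sigma)$ be the space of lifts for the pair $(\sigma,\sigma)$ with $\theta=\id$. It is a topological group with product
\[
(\pi,u)(\pi',u')=(\pi\pi',(\pi(u'_X)u_X)_X).
\]
The elements $\iota(v)=(\Ad v,(v\sigma_X(v^*))_X)$ form a normal subgroup. Let $\cG_0(\sigma)$ be its closure. Two lifts differ by an element of $\cG(\sigma)$, so we must show $\cG_0(\sigma)=\cG(\sigma)$.

\medskip\noindent
\textbf{Claim.} If $g=(\pi,u)\in\cG(\sigma)$, then $g\otimes\id\in\cG_0(\tau)$, where $\tau=\sigma\otimes\id$ acts on $\cQ\otimes\cR_0$.

\medskip
Take an aperiodic $s\in\Aut(\cR_0)$. Put $g_1=(\pi\otimes s,u\otimes1)$ and $g_2=(\id\otimes s,1)$, and write $g_i^k=(\pi_i^k,u^{i,k})$ for $k\in\mathbb{Z}$. The formulas
\[
\tau^i_{(X,k)}=\tau_X\pi_i^k,\qquad c^i_{(X,k),(X',l)}=\tau_X(u^{i,k}_{X'}),
\]
with morphisms represented as in $\tau$, extend additively to cocycle actions of the amenable category $\cS\boxtimes\mathrm{Vec}_{\mathbb{Z}}$. Indeed, the 2-cocycle identity follows from (ii) and $g_i^kg_i^l=g_i^{k+l}$, and naturality follows from (iii). Both actions are free since $s$ is aperiodic, and they scale the trace in the same way.

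Let $(\gamma,v)$ be a cocycle conjugacy from $\tau^1$ to $\tau^2$ given by Theorem \ref{thm:Tomatsu}. Put $v_X=v_{(X,0)}$, $w=v_{(1,1)}$ and $h=(\gamma,(v_X)_X)\in\cG(\tau)$. Applying (\ref{eq:cc}) to $(X,0)$ and $(1,1)$ in both orders, we get
\[
v_{(X,1)}=v_X\tau_X(w),\qquad \gamma(u_X\otimes1)v_{(X,1)}=w\pi_2(v_X).
\]
Together with $\gamma\pi_1=\Ad w\circ\pi_2\gamma$, this says $hg_1=\iota(w)g_2h$. Since $s$ is approximately inner, $g_2\in\cG_0(\tau)$. Hence $g_1\in\cG_0(\tau)$, and so $g\otimes\id=g_1g_2^{-1}\in\cG_0(\tau)$. This proves the Claim.

By Theorem \ref{thm:Tomatsu}, $\sigma$ is cocycle conjugate to $\sigma\otimes\id$. So we may assume $\cQ=\cQ_0\otimes\cR_0$ and $\sigma=\sigma^0\otimes\id$. Choose isomorphisms $\kappa_k\colon\cR_0\otimes\cR_0\to\cR_0$ with $\kappa_k(x\otimes1)=x$ for $x\in M_{2^k}(\mathbb{C})$. Then $\id\otimes\kappa_k$ conjugates $\tau$ to $\sigma$, morphisms included. It carries $g\otimes\id$ to an element of $\cG_0(\sigma)$, and these elements converge to $g$. \hfill$\Box$

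\section{Roberts actions with center}\label{sec:center}

Let $\cC$ be a strict rigid C$^*$-tensor category. We normalize standard solutions of the conjugate equations by $R_X^*R_X=\bar R_X^*\bar R_X=d(X)$.

\begin{df}
\upshape
(1) $\cC$ has \emph{subexponential growth} if $\limsup_k b_X(k)^{1/k}\le1$ for every $X$. Here $b_X(k)$ is the sum of $d(W)$ over the classes of simple objects $W\prec X^k$.

(2) A \emph{Roberts action} $\rho$ of $\cC$ on $\cP$ is a cocycle action with $c=1$. We denote a morphism of $\cC$ and its image by the same letter, and put $\phi_X(x)=d(X)^{-1}R_X^*\rho_{\bar X}(x)R_X$. The action is \emph{trace preserving} if $\Tr\circ\phi_X=d(X)^{-1}\Tr$ for all $X$.

(3) An \emph{isomorphism of standard invariants} of Roberts actions $\rho$ and $\sigma$ is a family of linear bijections $\theta$ satisfying (a) and (b) of Definition \ref{df:pair}, with $\theta(T)=T$ for all morphisms $T$ of $\cC$.
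\end{df}

For trace preserving actions, (c) holds automatically with $h=d(X)\phi_X(a)$. No freeness is assumed in the following theorem.

\begin{thm}\label{thm:Roberts}
Let $\cC$ have subexponential growth, and let $\rho$ and $\sigma$ be Roberts actions of $\cC$ on $\cP$ and $\cQ$, trace preserving in case {\upshape II}. Then every isomorphism $\theta$ of their standard invariants has a lift. In particular, $\rho$ and $\sigma$ are cocycle conjugate if their standard invariants are isomorphic.
\end{thm}

Let $\cD$ be the completion of this matched pair, and write $Z=L^\infty(Y,\mu)$ for a standard probability space. For $\eta\in\cD$, the formula
\[
E_\eta(D\times D')=1_D\,\rho_\eta(1_{D'})
\]
defines a projection valued measure on $Y\times Y$ with values in $(\rho_\eta,\rho_\eta)$. We have $aE_\eta(\Sigma)=E_\zeta(\Sigma)a$ for $a\in(\rho_\eta,\rho_\zeta)$, and $\theta\circ E_\eta$ is the corresponding measure for $\sigma_\eta$. We say that $\Sigma$ \emph{carries} $\eta$ if $E_\eta(\Sigma)=\rho_\eta(1)$. For $X\in\cC$, put
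\[
X|\Sigma=\bigl(X,E_X(\Sigma),\theta(E_X(\Sigma))\bigr)\in\cD .
\]
A subset of $Y\times Y$ is \emph{negligible} if both of its projections to $Y$ are null. Subsets of $Y\times Y$ are inverted and composed as relations.

\begin{lem}\label{lem:support}
{\upshape(1)} $X|\Sigma$ and $\bar X|\Sigma^{-1}$ satisfy the conjugate equations with solutions of norm at most $d(X)^{1/2}$.

{\upshape(2)} $X$ is carried by a Borel set $\Gamma_X$ whose horizontal and vertical sections have at most $d(X)^2$ points. For Borel $\Sigma\subset\Gamma_X$, we have $E_X(\Sigma)=0$ if and only if one, or equivalently each, projection of $\Sigma$ is null.

{\upshape(3)} Up to negligible sets, $\Gamma_1$ is the diagonal, $\Gamma_{\bar X}=\Gamma_X^{-1}$, $\Gamma_{X\oplus X'}=\Gamma_X\cup\Gamma_{X'}$ and $\Gamma_X\circ\Gamma_{X'}\subset\Gamma_{XX'}$.
\end{lem}

\noindent\textbf{Proof.}
(1) Put $p=E_X(\Sigma)$ and $\bar p=E_{\bar X}(\Sigma^{-1})$. For $f\in Z$ we have $fR_X=\rho_{\bar X}\rho_X(f)R_X$. Therefore
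\begin{equation}\label{eq:dual}
\bar pR_X=\rho_{\bar X}(p)R_X,\qquad p\bar R_X=\rho_X(\bar p)\bar R_X
\end{equation}
for rectangles $\Sigma$, and hence for all Borel sets. It follows that $\bar pR_X$ and $p\bar R_X$ are the required solutions.

(2) The identity $x=\bar R_X^*\rho_X(\rho_{\bar X}(x)R_X)$ gives the Pimsner--Popa inequality $x^*x\le d(X)^2\rho_X\phi_X(x^*x)$. The measure $\nu(\Sigma)=\int\phi_X(E_X(\Sigma))\,d\mu$ has the same null sets as $E_X$, and its second marginal is $\mu$. Its conditional measures over the second coordinate are given by $\nu^{y'}(\Sigma)=\phi_X(E_X(\Sigma))(y')$. By the inequality, $\nu^{y'}(\Sigma)\ge d(X)^{-2}$ for $\nu$-almost all $(y,y')\in\Sigma$.

Apply this to a countable algebra generating the Borel sets. We see that almost every $\nu^{y'}$ consists of atoms of mass at least $d(X)^{-2}$. Let $\Gamma_X^0$ be the set of these atoms. A subset of $\Gamma^0_X$ is $E_X$-null exactly when its second projection is null. By (\ref{eq:dual}), $p=0$ if and only if $\bar p=0$. Hence $\Gamma_X=\Gamma^0_X\cap(\Gamma^0_{\bar X})^{-1}$ has the stated properties.

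(3) Only the last inclusion needs a proof. By (2) and the Lusin--Novikov theorem, $\Gamma_X$ and $\Gamma_{X'}$ are countable unions of graphs of nonsingular partial Borel injections. Let $g$ and $g'$ be two of them, and put
\[
q=E_X(\mathrm{gr}\,g)\,\rho_X(E_{X'}(\mathrm{gr}\,g')).
\]
Then $\rho_{XX'}(f)q=(f\circ g'\circ g)q$ for $f\in Z$, so $q\le E_{XX'}(\mathrm{gr}(g'g))$. The homomorphism $E_X(\mathrm{gr}\,g)\rho_X(\cdot)$ is injective over the range of $g$. The central support of $E_{X'}(\mathrm{gr}\,g')$ is the domain of $g'$. Hence the central support of $q$ is the domain of $g'g$, and $\mathrm{gr}(g'g)\setminus\Gamma_{XX'}$ is negligible. \hfill$\Box$

\medskip

Fix self-conjugate objects $1\prec X_1\prec X_2\prec\cdots$ such that every simple object occurs in one of them. We fix one $\Gamma_X$ for each isomorphism class, and remove a saturated null set so that (3) holds everywhere. Then $\Lambda=\bigcup_n\Gamma_{X_n}$ is a nonsingular countable Borel equivalence relation, and it carries every object.

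\begin{lem}\label{lem:hyperfinite}
Up to a null set, $\Lambda$ is an increasing union of finite Borel equivalence relations $\Lambda_n\subset\Gamma_{X_n}$.
\end{lem}

\noindent\textbf{Proof.}
Let $\delta_n$ be the path distance in the graph $\Gamma_{X_n}$. By Lemma \ref{lem:support}, a ball of radius $k$ has at most $b_{X_n}(k)^2$ points. So, with $t_n=n/(n+1)$, the function $y'\mapsto t_n^{\delta_n(y,y')}$ is summable. Normalize it to a probability measure $m^y_n$ on the class of $y$. If $(y,y')\in\Gamma_{X_n}$, then $m_n^y\ge t_n^2m_n^{y'}$. Hence $\|m_n^y-m_n^{y'}\|_1\to0$ for all $(y,y')\in\Lambda$. Thus $\Lambda$ is amenable, and by \cite{CFW} it is almost everywhere an increasing union of finite relations $\Lambda_n'$. We take $\Lambda'_0$ to be trivial.

Define the $\Lambda_n$-class of $y$ to be the largest of its $\Lambda'_m$-classes $c$, with $m\le n$, such that $c\times c\subset\Gamma_{X_n}$. These relations increase to $\Lambda$. \hfill$\Box$

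\medskip

Let $\cD_n\subset\cD$ be the set of elements carried by $\Lambda_n$. Equivalently, $\rho_\eta(f)=f\rho_\eta(1)$ for all $\Lambda_n$-invariant $f\in Z$. So $\cD_n$ is a submonoid.

For the next two lemmas, fix $n$ and a Borel selector $s\colon Y\to Y$ for $\Lambda_n$. Put $Y_0=s(Y)$, $e=1_{Y_0}$ and $\Delta=\{(y,y)\mid y\in Y_0\}$. Let $\cE\subset\cD_n$ be the set of elements carried by $\Delta$. It is a monoid with unit $(1,e,e)$. It gives a matched pair on $\cP e$ and $\cQ e$, whose endomorphisms are $Ze$-linear.

\begin{lem}\label{lem:central}
$\cE$ has property {\upshape(L)}.
\end{lem}

\noindent\textbf{Proof.}
For each of the countably many classes of objects $X\succ1$, the projection $E_X(\Delta)$ has central support $e$. Choose $\eta_X\in\cE$ which is equivalent to $X|\Delta$ and unital on $\cP e$ and $\cQ e$. Let $\cE_0$ be the countable monoid generated by the $\eta_X$. Every element of $\cE$ is a subobject of some $\eta_X$. By Lemma \ref{lem:compress}, it suffices to treat $\cE_0$.

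Identify $\cP e$ and $\cQ e$ with $L^\infty(Y_0)\otimes\cF$, where $\cF=B(\ell^2)$ in case I and $\cF=\cR_{0,1}$ in case II \cite{Co}. In case II we may assume that both traces are $\mu\otimes\Tr$, since $\cR_{0,1}$ has a trace scaling flow. For $\eta\in\cE_0$, the maps $\rho_\eta$ and $\sigma_\eta$ decompose into fields of unital endomorphisms $\rho^y_\eta$ and $\sigma^y_\eta$ of $\cF$.

For $\eta_1,\dots,\eta_r\in\cE_0$, the matrices with entries in $(\rho_{\eta_j},\rho_{\eta_i})$ form the relative commutant of $\bigoplus_i\rho_{\eta_i}(\cdot)$ in $M_r(\cP e)$. Its fibers are the corresponding relative commutants in $M_r(\cF)$. On this algebra $\theta$ is a $Ze$-linear $*$-isomorphism, so it decomposes into maps $\theta^y$. Conditions (a)--(c) can be tested on countable dense sets. Hence $(\rho^y,\sigma^y,\theta^y)$ is a matched pair over $\cE_0$ for almost every $y$.

Let $\cE^y$ be the unital part of its completion. It has subobjects, and it has direct sums because $\eta_{X\oplus X'}\cong\eta_X\oplus\eta_{X'}$. By Lemma \ref{lem:support}(1), it is rigid, and $\eta_X$ has dimension at most $d(X)$ in $\cE^y$.

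We show that $\cE^y$ is amenable. Let $X\succ1$ be self-conjugate, and let $F_k$ be the set of classes of simple subobjects of $\eta_X^k$ in $\cE^y$. Let $\Omega_k\in\cC$ be the multiplicity free sum of the simple subobjects of $X^k$. Then $\eta_X^k$ is a subobject of a finite multiple of $\eta_{\Omega_k}$. Therefore
\[
|F_k|:=\sum_{\xi\in F_k}d(\xi)^2\le d(\Omega_k)^2=b_X(k)^2 .
\]
The $F_k$ increase, so $\inf_k|F_{k+1}|/|F_{k-1}|=1$. For nonempty $F\subset F_1$ we have $F_{k-1}\subset F\cdot F_k\subset F_{k+1}$. Every finite set of simple objects lies in $F_1$ for some $X$. This proves the F\o lner condition.

By Proposition \ref{prop:factor} and Lemma \ref{lem:compress}, almost every fiber has property (L). Its lifts are the solutions in $\Aut(\cF)\times U(\cF)^{\cE_0}$ of countably many equations, which are jointly Borel in $y$ and the unknowns. The Jankov--von Neumann theorem gives a measurable field of lifts, and its direct integral belongs to $I(\cE_0)$.

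Conversely, any $c,c'\in I(\cE_0)$ decompose into fields of lifts $c(y)$ and $c'(y)$. Fix a compatible metric on $\Aut(\cF)\times U(\cF)^{\cE_0}$. We can select unitaries $v_k(y)$ measurably so that $v_k(y)\cdot c(y)$ is within $1/k$ of $c'(y)$. By dominated convergence, $v_k\cdot c\to c'$. \hfill$\Box$

\medskip

The next lemma extends a lift from the transversal to the whole space. The isomorphism is recovered as in Longo's reconstruction of an inclusion from its canonical endomorphism \cite{Lo}. The unitaries are recovered by a formula of the form (\ref{eq:W}).

\begin{lem}\label{lem:finite}
$\cD_n$ has property {\upshape(L)}.
\end{lem}

\noindent\textbf{Proof.}
Put $\Sigma=\{(s(y),y)\mid y\in Y\}\subset\Gamma_{X_n}$. By Lemma \ref{lem:support}(2), the central supports of $E_{X_n}(\Sigma)$ and $E_{\bar X_n}(\Sigma^{-1})$ are $e$ and $1$. Choose $\xi,\bar\xi\in\cD_n$ equivalent to $X_n|\Sigma$ and $\bar X_n|\Sigma^{-1}$ such that
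\[
\rho_\xi\colon\cP\to\cP e,\qquad\rho_{\bar\xi}\colon\cP e\to\cP
\]
are unital, and likewise for $\sigma$.

By Lemma \ref{lem:support}(1), there are $R_0\in(\id,\rho_{\bar\xi\xi})$ and $\bar R_0\in(\id,\rho_{\xi\bar\xi})$ with $\rho_{\bar\xi}(\bar R_0^*)R_0=1$. Then $R_0^*R_0\in Z$ is invertible, and $x=\rho_{\bar\xi}(\bar R_0^*\rho_\xi(x))R_0$ for $x\in\cP$. So the isometries $R=R_0(R_0^*R_0)^{-1/2}$ and $\tilde R=\theta(R)$ satisfy
\begin{equation}\label{eq:span}
\cP=\rho_{\bar\xi}(\cP e)R,\qquad \cQ=\sigma_{\bar\xi}(\cQ e)\tilde R .
\end{equation}
The map $\tilde R^*\sigma_{\bar\xi}(\cdot)\tilde R$ is a normal left inverse of $\sigma_\xi$. In particular $\sigma_\xi$ is injective, and so is $\rho_\xi$.

The unital elements generate $\cD_n$, since $E_X(\Lambda_n)$ has central support $1$ when $X\succ1$. By Lemma \ref{lem:compress}, it is enough to define lifts on them. For unital $\eta\in\cD_n$, put $\hat\eta=\xi\eta\bar\xi$. It is carried by $\Lambda_n\cap(Y_0\times Y_0)=\Delta$, so it belongs to $\cE$. Put $\gamma=\xi\bar\xi$.

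Let $c_0=(\pi_0,u)\in I(\cE)$. For unital $\eta$ and $\zeta$, the isometry $\rho_{\xi\eta}(R)$ intertwines $\rho_{\widehat{\eta\zeta}}$ and $\rho_{\hat\eta\hat\zeta}$. Hence (ii) and (iii) give
\begin{equation}\label{eq:key}
\pi_0(\rho_{\xi\eta}(R))\,u_{\widehat{\eta\zeta}}
=u_{\hat\eta}\,\sigma_{\xi\eta}\bigl(\sigma_{\bar\xi}(u_{\hat\zeta})\tilde R\bigr).
\end{equation}
Set $\psi=\Ad u_\gamma^*\circ\pi_0\rho_\xi$. Then $\psi\rho_{\bar\xi}=\sigma_\xi\sigma_{\bar\xi}\pi_0$, and (\ref{eq:key}) with $\eta=\zeta=1$ gives $\psi(R)=\sigma_\xi(\sigma_{\bar\xi}(u_\gamma)\tilde R)$. By (\ref{eq:span}), $\psi(\cP)=\sigma_\xi(\cQ)$. So $\pi=\sigma_\xi^{-1}\psi$ is an isomorphism from $\cP$ onto $\cQ$, and $\pi\rho_{\bar\xi}=\sigma_{\bar\xi}\pi_0$.

Next take $\eta=1$ in (\ref{eq:key}). We obtain $\psi(R)u_\gamma^*u_{\hat\zeta}=\sigma_\xi(\sigma_{\bar\xi}(u_{\hat\zeta})\tilde R)$. Therefore
\begin{equation}\label{eq:w}
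u_\gamma^*u_{\hat\zeta}=\sigma_\xi(w_\zeta),\qquad\mbox{where } w_\zeta=\pi(R^*)\,\sigma_{\bar\xi}(u_{\hat\zeta})\,\tilde R .
\end{equation}
In particular $w_\zeta$ is unitary, $w_1=1$, and $\pi(R)w_\zeta=\sigma_{\bar\xi}(u_{\hat\zeta})\tilde R$. Multiplying (\ref{eq:key}) by $u_\gamma^*$ on the left and applying $\sigma_\xi^{-1}$, we get
\begin{equation}\label{eq:key2}
\pi\rho_\eta(R)\,w_{\eta\zeta}=w_\eta\,\sigma_\eta(\pi(R)w_\zeta).
\end{equation}

We check that $(\pi,w)$ is a lift. The relation $\pi\rho_\eta(x)w_\eta=w_\eta\sigma_\eta\pi(x)$ holds for $x=R$, by (\ref{eq:key2}) with $\zeta=1$. It holds for $x=\rho_{\bar\xi}(a)$, because
\[
\sigma_\xi(\pi\rho_\eta(x)w_\eta)=u_\gamma^*\pi_0\rho_{\hat\eta}(a)u_{\hat\eta}
=u_\gamma^*u_{\hat\eta}\sigma_{\hat\eta}\pi_0(a)=\sigma_\xi(w_\eta\sigma_\eta\pi(x)).
\]
By (\ref{eq:span}), it holds for all $x$. Now (ii) follows from (\ref{eq:key2}) by cancelling the isometry $\pi\rho_\eta(R)$. For $a\in(\rho_\eta,\rho_\zeta)$ we have $\rho_\xi(a)\in(\rho_{\hat\eta},\rho_{\hat\zeta})$, so
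\[
\sigma_\xi(\pi(a)w_\eta)=u_\gamma^*\pi_0(\rho_\xi(a))u_{\hat\eta}=u_\gamma^*u_{\hat\zeta}\sigma_\xi(\theta(a))=\sigma_\xi(w_\zeta\theta(a)).
\]
This is (iii). In case II, (c) gives a nonsingular $h\in Z_+$ with $\Tr\circ\rho_\xi=\Tr(h\,\cdot)$ and $\Tr\circ\sigma_\xi=\Tr(h\,\cdot)$. Then $\Tr(h\pi(x))=\Tr(\psi(x))=\Tr(hx)$ for $x\geq 0$, so $\pi$ preserves the trace.

We have defined a map $\mathrm{Ext}\colon I(\cE)\to I(\cD_n)$, $c_0\mapsto(\pi,w)$. It is continuous, since $\sigma_\xi$ has a normal left inverse. Substituting into the definition of $\psi$ and into (\ref{eq:w}) shows
\[
\mathrm{Ext}(v\cdot c_0)=\sigma_{\bar\xi}(v)\cdot\mathrm{Ext}(c_0),\qquad v\in U(\cQ e).
\]
If $c=(\pi,u)\in I(\cD_n)$, then $u_{\hat\zeta}=u_\xi\sigma_\xi(u_\zeta\sigma_\zeta(u_{\bar\xi}))$, and the same substitution gives $\mathrm{Ext}(c|_\cE)=u_{\bar\xi}^*\cdot c$. Hence every orbit in $I(\cD_n)$ meets the range of $\mathrm{Ext}$, and property (L) passes from $\cE$ to $\cD_n$. \hfill$\Box$

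\medskip
\noindent\textbf{Proof of Theorem \ref{thm:Roberts}.}
Each $\cD_m$ is generated by a countable submonoid. By Lemma \ref{lem:compress}, $I(\cD_m)$ has a compatible complete metric $d_m$. The restriction maps between these spaces are continuous and equivariant.

We choose $c_n\in I(\cD_n)$ inductively. Given $c_n$, take any $c\in I(\cD_{n+1})$. By Lemma \ref{lem:finite}, the orbit of $c|_{\cD_n}$ is dense. So there is a unitary $v$ such that $c_{n+1}=v\cdot c$ satisfies
\[
d_m(c_{n+1}|_{\cD_m},c_n|_{\cD_m})<2^{-n}\qquad(m\le n).
\]
For each $m$, the sequence $c_n|_{\cD_m}$ converges. The limits are compatible, and they define a lift $(\pi,u)$ on $\bigcup_m\cD_m$.

For $X\in\cC$, put $p_{X,m}=E_X(\Lambda_m)$ and $u_{X,m}=u_{X|\Lambda_m}$. Then $p_{X,m}\uparrow1$, and (iii) gives
\[
u_{X,m}=u_{X,m+1}\theta(p_{X,m})=\pi(p_{X,m})u_{X,m+1}.
\]
Hence $u_{X,m}$ converges strongly$^*$ to a unitary $u_X\in(\sigma_X\pi,\pi\rho_X)$. If $a\in(\rho_X,\rho_{X'})$, then $ap_{X,m}=p_{X',m}a$. So (iii) holds at level $m$ and passes to the limit. Finally, $(X|\Lambda_m)(X'|\Lambda_m)$ is a subobject of $XX'|\Lambda_m$, whence
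\[
u_{X,m}\sigma_X(u_{X',m})=u_{XX'}\,\theta\bigl(p_{X,m}\rho_X(p_{X',m})\bigr).
\]
Letting $m\to\infty$ gives (ii). \hfill$\Box$

\section{Compact group actions}\label{sec:group}

Let $G$ be a second countable compact group, and let $\alpha$ be a continuous action of $G$ on $\cM=\cR_0$ or $\cR_{0,1}$. Since $G$ is compact, $\alpha$ preserves the trace. Let $\lambda$ and $r$ be the left and right regular representations. Put
\[
\tM=\cM\otimes B(L^2(G))\otimes B(\ell^2),\qquad\tilde\alpha=\alpha\otimes\Ad r\otimes\id .
\]
The fixed point algebra of $\tilde\alpha$ is $\cP=(\cM\rtimes_\alpha G)\otimes B(\ell^2)$. It is injective, and the tensor product trace $\Tr$ is semifinite on it. Two actions $\alpha$ and $\beta$ are \emph{stably conjugate} if $\tilde\alpha$ and $\tilde\beta$ are conjugate.

Following \cite{Ro}, let $\cC$ be the set of finite dimensional $G$-invariant Hilbert spaces $H$ of isometries in $B(L^2(G)\otimes\ell^2)$ with support $1$. This means $\sum_iV_iV_i^*=1$ for an orthonormal basis $(V_i)$ of $H$. With products $HL$, and with morphisms from $H$ to $L$ given by the invariant elements of $LH^*$, it is a strict category equivalent to $\mathrm{Rep}(G)$. It acts on $\cP$ by
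\[
\rho_H(x)=\sum_iV_ixV_i^*,\qquad\phi_H(x)=\frac1{\dim H}\sum_iV_i^*xV_i .
\]
This Roberts action is trace preserving. The matrix coefficients of subrepresentations of $H^k$ are homogeneous polynomials of degree $k$ in those of $H$. Hence $b_H(k)$ grows at most polynomially.

The $G$-finite elements of $\tM$ form a dense $*$-subalgebra $\cA=\bigoplus_H\cP H$, where $H$ runs over representatives of the irreducible classes, and $\cP H\cong\cP\otimes H$. Indeed, if $(y_i)$ transforms like $(V_i)$, then $y_i=xV_i$ with $x=\sum_iy_iV_i^*\in\cP$. Uniqueness of the coefficients follows from Schur orthogonality.

\begin{lem}
$\cM\rtimes_\alpha G$ is either of type {\upshape I} or of type {\upshape II}.
\end{lem}

\noindent\textbf{Proof.}
Let $z$ be the type I central projection of $\cP$, and put $q=z\rho_H(1-z)$. The algebra $q\cP q$ is of type I, and it has a trace preserving expectation onto $\rho_H(\cP)q$. So $\rho_H(\cP)q$ is of type I. It is also a quotient of the type II algebra $\cP(1-z)$, whence $q=0$. Thus $zV(1-z)=0$ for all $V\in H$ and all $H$. This gives $z\cA(1-z)=0$, and $z\in\{0,1\}$ because $\tM$ is a factor. \hfill$\Box$

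\begin{df}
\upshape
(1) The \emph{characteristic algebra} of $\alpha$ is
\[
K(\alpha)=\cM'\cap(\cM\rtimes_\alpha G),
\]
together with the action $\Ad\lambda_g$ of $G$ and the restriction of the dual coaction $\hat\alpha\colon K(\alpha)\to K(\alpha)\otimes L(G)$. An isomorphism of characteristic algebras is a $*$-isomorphism which intertwines both. The fixed point algebra $K(\alpha)^G$ is the center $Z$ of $\cM\rtimes_\alpha G$.

(2) Let $\cM=\cR_0$ and $p_\alpha=\int_G\lambda_g\,dg$. If the crossed product is of type II, the \emph{inner invariant} of $\alpha$ is the state $z\mapsto\Tr(zp_\alpha)$ on $Z$. If it is of type I, the inner invariant is the rank of $p_\alpha$, an integer valued function on the spectrum of $Z$.
\end{df}

We can now classify compact group actions.

\begin{thm}\label{thm:main}
Let $\alpha$ and $\beta$ be actions of a second countable compact group $G$ on $\cM=\cR_0$ or $\cR_{0,1}$.

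{\upshape(1)} $\alpha$ and $\beta$ are stably conjugate if and only if their crossed products are both of type {\upshape I} or both of type {\upshape II}, and $K(\alpha)\cong K(\beta)$.

{\upshape(2)} If $\cM=\cR_{0,1}$, or if the crossed products are of type {\upshape II}, these conditions are equivalent to cocycle conjugacy of $\alpha$ and $\beta$.

{\upshape(3)} If $\cM=\cR_0$, then $\alpha$ and $\beta$ are conjugate if and only if their crossed products are both of type {\upshape I} or both of type {\upshape II}, and some isomorphism $K(\alpha)\to K(\beta)$ preserves the inner invariants.
\end{thm}

Tensoring with the trivial action on $\cR_0$ does not change the characteristic algebra, and it produces a crossed product of type II. When the crossed product is already of type II, it does not change the inner invariant either. Since $\cR_0^\alpha$ is a corner of the crossed product, we obtain the following.

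\begin{cor}
Let $\alpha$ and $\beta$ be actions of $G$ on $\cR_0$.

{\upshape(1)} $\alpha$ is conjugate to $\alpha\otimes\id_{\cR_0}$ if and only if $\cR_0^\alpha$ is not of type {\upshape I}.

{\upshape(2)} $\alpha\otimes\id_{\cR_0}$ and $\beta\otimes\id_{\cR_0}$ are cocycle conjugate if and only if $K(\alpha)\cong K(\beta)$.
\end{cor}

\noindent\textbf{Proof of Theorem \ref{thm:main}.}
Let $\cQ$ be the fixed point algebra of $\tilde\beta$, and let $\sigma$ be the Roberts action of $\cC$ on it. Put $C_\alpha=\cP'\cap\tM$ and $C_\beta=\cQ'\cap\tM$. If $c\in C_\alpha$ and $V,W\in H$, then $V^*cW\in C_\alpha$, because $\rho_H(\cP)\subset\cP$. The following is an instance of the correspondence between Yetter--Drinfeld algebras and tensor categories in \cite{NY}.

\medskip\noindent
\textbf{Claim.} Isomorphisms $\kappa\colon K(\alpha)\to K(\beta)$ correspond bijectively to $G$-equivariant isomorphisms $\vartheta\colon C_\alpha\to C_\beta$ satisfying
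\begin{equation}\label{eq:YD}
\vartheta(V^*cW)=V^*\vartheta(c)W\qquad(V,W\in H\in\cC).
\end{equation}
Corresponding maps agree on $Z$.

\medskip
We may ignore the factor $B(\ell^2)$ when computing $C_\alpha$. Let $J$ be the modular conjugation of $\cM$, and let $w_g$ be the canonical implementation of $\alpha_g$. The crossed product is in standard form on $L^2(\cM)\otimes L^2(G)$. Conjugation by its modular conjugation is an antilinear isomorphism $j_\alpha$ onto the commutant, and
\[
j_\alpha(x)=JxJ\otimes1\quad(x\in\cM),\qquad j_\alpha(\lambda_g)=w_g\otimes r_g
\]
by \cite{Ha}. Since $(\cM'\otimes1)'=\cM\otimes B(L^2(G))$, the map $j_\alpha$ carries $K(\alpha)$ onto $C_\alpha$. It carries $\Ad\lambda_g$ to $\tilde\alpha_g$, and it is the adjoint operation on $Z$.

Write $\tilde\alpha_g(V_l)=\sum_iV_iU_{il}(g)$ for an orthonormal basis of $H$, and regard the $U_{il}$ as elements of $L^\infty(G)\subset B(L^2(G))$. The elements $x_k=\sum_lV_lU_{kl}^*$ belong to $\cP$. They satisfy $x_k^*x_m=\delta_{km}$ and $V_l=\sum_kx_kU_{kl}$. Hence
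\[
V_i^*cV_l=\sum_kU_{ki}^*\,c\,U_{kl}\qquad(c\in C_\alpha).
\]
The map on the right sends $j_\alpha(x\lambda_g)$ to $U_{il}(g)j_\alpha(x\lambda_g)$. Let $\omega_{il}$ be the normal functional on $L(G)$ with $\omega_{il}(\lambda_g)=\overline{U_{il}(g)}$. It follows that
\[
V_i^*j_\alpha(a)V_l=j_\alpha\bigl((\id\otimes\omega_{il})\hat\alpha(a)\bigr)\qquad(a\in K(\alpha)).
\]
These functionals separate $L(G)$. So $\vartheta=j_\beta\kappa j_\alpha^{-1}$ is the required correspondence, and the Claim is proved.

\medskip
(1) Let $\Pi$ be a conjugacy from $\tilde\alpha$ to $\tilde\beta$. Then $\Pi(\cP)=\cQ$, so the types agree, and $\Pi(C_\alpha)=C_\beta$. For $V\in H$ we have $\Pi(V)=uV$, where $u=\sum_i\Pi(V_i)V_i^*$ is a unitary in $\cQ$. Since $u$ commutes with $C_\beta$, the restriction of $\Pi$ satisfies (\ref{eq:YD}). Thus $K(\alpha)\cong K(\beta)$.

Conversely, suppose that the types agree, and take $\kappa$ and $\vartheta$ as in the Claim. Let $(V_l)$ and $(W_i)$ be orthonormal bases of $H$ and $L$. An element $a\in\tM$ belongs to $(\rho_H,\rho_L)$ exactly when it is $G$-invariant and all $W_i^*aV_l$ lie in $C_\alpha$. Hence
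\[
\theta(a)=\sum_{i,l}W_i\,\vartheta(W_i^*aV_l)\,V_l^*
\]
defines a bijection $(\rho_H,\rho_L)\to(\sigma_H,\sigma_L)$. It preserves compositions and adjoints, and it fixes the morphisms of $\cC$. For a third object $N$ with orthonormal basis $(N_k)$, we have
\begin{align*}
(N_kW_i)^*\rho_N(a)(N_mV_l)&=\delta_{km}W_i^*aV_l,\\
(W_iN_k)^*a(V_lN_m)&=N_k^*(W_i^*aV_l)N_m .
\end{align*}
The first identity gives $\theta(\rho_N(a))=\sigma_N(\theta(a))$. The second, together with (\ref{eq:YD}), shows that $\theta(a)$ is unchanged when $a$ is regarded as an element of $(\rho_{HN},\rho_{LN})$. So $\theta$ is an isomorphism of standard invariants.

By Theorem \ref{thm:Roberts}, $\theta$ has a lift $(\pi,u)$. Define
\begin{equation}\label{eq:Pi}
\Pi(xV)=\pi(x)u_HV\qquad(x\in\cP,\ V\in H)
\end{equation}
for irreducible representatives $H$. This gives an equivariant linear bijection between the algebras of $G$-finite elements. By (iii), formula (\ref{eq:Pi}) holds for every $H\in\cC$. The identities
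\[
u_HV\pi(x)=\pi(\rho_H(x))u_HV,\qquad u_HVu_LW=u_{HL}VW
\]
show that $\Pi$ is multiplicative. For $V\in H$, there is $\bar V\in\bar H$ with $V^*=R_H^*\bar V$. Since $\pi(R_H)=u_{\bar H}\sigma_{\bar H}(u_H)R_H$, we get
\[
\Pi(V^*)=\pi(R_H^*)u_{\bar H}\bar V=R_H^*\bar Vu_H^*=\Pi(V)^* .
\]
Finally, $\Pi$ intertwines the expectations onto $\cP$ and $\cQ$, and it restricts to $\pi$ on $\cP$. So it extends to an automorphism of $\tM$ which conjugates $\tilde\alpha$ to $\tilde\beta$. Note that $\Pi=\kappa$ on $Z$, and that $\Pi$ preserves $\Tr$ in the type II case.

\medskip
(2) If $\beta_g=\Ad v_g\circ\alpha_g$ for a cocycle $v$, then $\lambda_g\mapsto v_g\lambda_g$ identifies the crossed products and the characteristic algebras. So the conditions in (1) are necessary for cocycle conjugacy.

Conversely, let $\Pi$ be as above. Let $p=p_\alpha\otimes e_{11}=p_\beta\otimes e_{11}\in\tM$, where $p_\alpha=p_\beta$ is the projection onto the constant functions in $L^2(G)$. Then $p\tM p=\cM$, and $\tilde\alpha$, $\tilde\beta$ restrict to $\alpha$, $\beta$ on this corner. Under either hypothesis, $\Tr(\Pi(p))=\Tr(p)$. Choose $v\in\tM$ with $v^*v=\Pi(p)$ and $vv^*=p$. Then $v\tilde\beta_g(v^*)$ is a $\beta$-cocycle in $p\tM p$, and $x\mapsto v\Pi(x)v^*$ conjugates $\alpha$ to the perturbation of $\beta$ by this cocycle.

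\medskip
(3) The conditions are clearly necessary. Suppose that $\kappa$ preserves the inner invariants. In the type II case, the finite projections $\Pi(p)$ and $p$ satisfy $\Tr(z\Pi(p))=\Tr(zp)$ for all $z\in Z(\cQ)$. In the type I case, they have the same rank function. In both cases they are equivalent in $\cQ$. So we can take $v\in\cQ$ in the proof of (2), and then the cocycle is trivial. \hfill$\Box$

\bigskip
\noindent\textbf{Remark.}
(1) The proof shows that every isomorphism $K(\alpha)\to K(\beta)$ is induced by a stable conjugacy, provided that the types agree. To verify this, observe that (iii) and (\ref{eq:Pi}) give $\Pi(W_i^*aV_l)=W_i^*\theta(a)V_l$, so $\Pi=\vartheta$ on $C_\alpha$.

(2) The type cannot be dropped from the invariant. Let $\alpha$ be the dual action of $\mathbb{T}$ on $\cR_0=L^\infty(Y)\rtimes\mathbb{Z}$, for a free ergodic probability measure preserving transformation. Then $K(\alpha)\cong K(\alpha\otimes\id_{\cR_0})$, but the two crossed products are of types I and II.

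\bigskip
Let us see what the invariant becomes in the known cases.

\begin{exam}
\upshape
Let $G$ be finite, and let $N$ be the normal subgroup acting by inner automorphisms, say $\alpha_h=\Ad v_h$ for $h\in N$. Then $K(\alpha)$ is the twisted group algebra spanned by the unitaries $v_h^*\lambda_h$. The coaction is its grading by $N$. The multiplication and the $G$-action give the two components of the characteristic invariant. So Theorem \ref{thm:main} recovers the completeness of the invariants of \cite{Jo}.
\end{exam}

\begin{exam}
\upshape
If $G$ is abelian, the coaction is the dual action of $\hat G$. Its restriction to $Z$ is the ergodic action which underlies the classification of \cite{JT}, and $\Lambda$ is its orbit equivalence relation.
\end{exam}

\begin{exam}
\upshape
If $\alpha$ is minimal, then $K(\alpha)=\mathbb{C}$. The crossed product is a factor of type II, and the inner invariant is trivial. We recover the uniqueness of minimal actions on $\cR_0$ \cite{PW}, \cite{MT-min}.
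\end{exam}

The trace entered our argument through Theorem \ref{thm:Tomatsu}, where it makes free actions centrally free. On factors of type III, the modular automorphism group must also be taken into account. For abelian groups this was done by Kawahigashi and Takesaki \cite{KT}.

\bigskip
\noindent\textbf{Problem.} Extend Theorem \ref{thm:main} to actions of arbitrary compact groups on injective factors of type III.

\end{document}
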